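\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ext}{ex}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Unconditional bases in nonseparable $L^p$-spaces]{On unconditional bases in $L^p$-spaces of density less than $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract}: Enflo and Rosenthal proved that, for a finite measure $\mu$ and $1<p<\infty$, $p\ne2$, the space $L^p(\mu)$ has no unconditional basis once its density reaches $\aleph_\omega$. We show that this cardinal cannot be lowered. If Jensen's principles $\square_{\omega_k}$, $1\le k<n$, hold, then every $L^p$-space of density $\aleph_n$ has an unconditional basis. Thus, in the constructible universe $\mathbf L$, and more generally whenever no $\omega_k$ is a Mahlo cardinal in $\mathbf L$, the space $L^p(\mu)$ has an unconditional basis if and only if its density is less than $\aleph_\omega$. The main tool, proved in ZFC, is a Littlewood--Paley inequality for any family of linear orders under which every finite set has boundedly many maxima. The results extend to symmetric spaces and, in particular, to Orlicz spaces.

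\vskip 0.4cm

By the classical theorem of Paley and Marcinkiewicz, the Haar system is an unconditional basis of $L^p[0,1]$ for $1<p<\infty$ (see \cite[\S\,2.c]{LT}). The Haar functions are built from a sequence of independent signs, revealed one after another. Maharam's theorem reduces an arbitrary $L^p$-space to the spaces $L^p(\{-1,1\}^\kappa)$, in which the signs are indexed by a cardinal $\kappa$. It is therefore natural to ask for which $\kappa$ these spaces have an unconditional basis.

In 1973, Enflo and Rosenthal \cite{ER} proved that, if $p\ne2$ and $\mu$ is finite, then $L^p(\mu)$ has no unconditional basis when its density is at least $\aleph_\omega$. Their theorem says nothing about the densities $\aleph_n$, $1\le n<\omega$. Forty years later, Johnson and Schechtman \cite{JS} reported an unsuccessful attempt to decide the first of these cases. The present paper deals with the whole gap, and above all with the densities $\aleph_2,\aleph_3,\dots$.

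The difficulty is easy to locate. Martingale differences along a well-ordering of the signs split $L^p(\{-1,1\}^{\omega_n})$ unconditionally into summands of smaller density. To continue, one has to reorder the signs, and each summand needs its own order. So one needs a single estimate for infinitely many filtrations, which an iteration of Paley's inequality does not give.

The plan of our proof resembles that of Astashkin's study \cite{A} of subspaces spanned by independent copies of a function. There, a sum is first replaced by its square function. Then one function, constructed from dilations, is shown to dominate the whole unit ball. Finally, this majorant is used to carry the estimate over to a smaller space. Our proof has three analogous steps, although no result of \cite{A} is needed. Our majorant comes from the iteration of Rubio de Francia \cite{RdF}, and it carries the estimate from $L^q$ to $L^{2q}$, as in Cotlar's method \cite{Co}. The new point is that one pointwise inequality makes the majorant a Muckenhoupt weight for all the filtrations at once.

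The combinatorial side of the problem has its own history. Ditor \cite{D} asked for lattices of cardinality $\aleph_n$ with finite principal ideals, in which each element has at most $n+1$ lower covers. Consistent examples were found by Wehrung \cite{We} for $n=2$, and by Notaro \cite{N1} for all $n$ from square principles. The related cofinal families of finite VC-dimension are studied in \cite{BBKS,BKP}. The orders that we construct are close relatives of these objects, and the construction adapts Todorcevic's function $\rho$ \cite{T}.

The paper is arranged as follows. Notation and quoted results are collected in \S\,\ref{prel}. The lemmas on orders, martingales and ordinals are proved in \S\,\ref{aux}. In \S\,\ref{main1} and \S\,\ref{main2} we obtain the Littlewood--Paley inequality (Theorem \ref{thLP}). In \S\,\ref{main3} it is used to construct unconditional bases in density $\aleph_n$ (Theorem \ref{thbasis}). In \S\,\ref{main4} we show that $\aleph_\omega$ is the exact threshold, both for $L^p$ and for symmetric spaces (Theorems \ref{thLp} and \ref{thsym}).

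For $n\ge2$ the existence of a basis is proved under square principles. These hold in $\mathbf L$, and they can fail only if $\mathbf L$ has a Mahlo cardinal. This is enough to show that ZFC, if consistent, does not allow $\aleph_\omega$ to be replaced by any $\aleph_n$ in the Enflo--Rosenthal theorem. We do not know whether the assumption can be dropped (see Remark \ref{remZFC}).

\section{Preliminaries.}\label{prel}

All spaces are real. A family $(e_i)$ of nonzero vectors with dense linear span is an {\it unconditional basis} with constant $K$ if $\|\sum\pm c_ie_i\|\le K\|\sum c_ie_i\|$ for all finite sums and all signs.

\subsection{Walsh functions and symmetric spaces.}\label{prel1}

For a set $I$, let $\Omega_I=\{-1,1\}^I$, with the product measure $\Prob$ and expectation $\E$. The coordinates are denoted by $r_a$, $a\in I$. The {\it Walsh functions} are $w_A=\prod_{a\in A}r_a$, where $A\subset I$ is finite, and $\hat f(A)=\E(fw_A)$. The conditional expectation with respect to $(r_a)_{a\in F}$ is denoted by $\E_F$. It fixes $w_A$ if $A\subset F$ and annihilates it otherwise.

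By Maharam's theorem (see \cite[Chapter~5]{Lac}), every $L^p(\mu)$ is isometric to an $\ell^p$-sum of spaces $L^p(\Omega_I)$, and the sum is at most countable if $\mu$ is finite. For infinite $I$, the density of $L^p(\Omega_I)$ equals $|I|$.

Let $X$ be a separable symmetric space on $[0,1]$ with $\|\chi_{[0,1]}\|_X=1$, and let $X'$ be its associated space. Then $X(\Omega_I)$ consists of the functions on $\Omega_I$ whose decreasing rearrangement belongs to $X$. Walsh polynomials are dense in $X(\Omega_I)$, and every bounded functional on it is given by an integrable function. We write $p_X\le q_X$ for the Boyd indices of $X$. For an Orlicz space $L_M$ they are the Matuszewska--Orlicz indices $\alpha_M^\infty\le\beta_M^\infty$.

We use two facts from \cite[\S\,2.b, 2.c]{LT}. By Boyd's theorem, if $1\le p<p_X\le q_X<q<\infty$, then an operator bounded on $L^p$ and $L^q$ is bounded on $X$, with a bound depending only on $X,p,q$ and these two norms. Further, $X$ embeds into a space with an unconditional basis if and only if $1<p_X\le q_X<\infty$.

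\subsection{Weighted square functions.}\label{prel2}

For a linear order $<$ on a finite set $I$, put
$$
\Delta^<_af=\sum_{A\ne\emptyset:\ \max_<A=a}\hat f(A)w_A,\qquad a\in I.
$$
These are the differences of a dyadic martingale. For every $K$ there is $c=c(K)\ge1$ with the following property. If $W>0$ and $\E_FW\cdot\E_F(W^{-1})\le K$ for all initial segments $F$ of $<$, including the empty one, then
\begin{equation}\label{weight}
c^{-1}\E(f^2W)\le\sum_{a\in I}\E\big((\Delta^<_af)^2W\big)\le c\,\E(f^2W)\qquad\text{whenever }\E f=0.
\end{equation}
Indeed, changes of signs in the Haar expansion are uniformly bounded on $L^2(W)$ for dyadic $A_2$-weights (see, e.g., \cite{Wi}), and \eqref{weight} follows by averaging over the signs.

\subsection{Square principles.}\label{prel3}

Let $\kappa$ be an infinite cardinal. The principle $\square_\kappa$ asserts that each limit ordinal $\gamma<\kappa^+$ has a closed unbounded subset $C_\gamma$ of order type at most $\kappa$, so that $C_\delta=C_\gamma\cap\delta$ whenever $\delta<\gamma$ is a limit point of $C_\gamma$. For $\kappa=\omega$ this is true in ZFC: take sets of order type $\omega$. Jensen \cite{J} proved that $\square_\kappa$ holds in $\mathbf L$ for every $\kappa$, and that, if $\square_{\omega_k}$ fails, then $\omega_{k+1}$ is a Mahlo cardinal in $\mathbf L$.

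\section{Auxiliary results.}\label{aux}

\subsection{Families of linear orders.}\label{aux1}

Let $\cO$ be a nonempty family of linear orders on a set $I$. For a finite nonempty set $A\subset I$ put
$$
\ext A=\{\max\nolimits_\prec A:\ \prec\,\in\cO\},\qquad
\cl A=\{b\in I:\ b\preceq\max\nolimits_\prec A\ \text{ for all }\prec\,\in\cO\},
$$
and let $\ext\emptyset=\cl\emptyset=\emptyset$. The {\it breadth} of $\cO$ is $\sup_A|\ext A|$. We call $\cO$ {\it locally finite} if all the sets $\cl A$ are finite. A finite set $B$ is {\it free} if $\ext B=B$.

A set is {\it closed} if it is an intersection of initial segments of orders from $\cO$. Thus $\cl A$ is the least closed set containing $A$. A linear order on $I$ is {\it admissible} if all its initial segments are closed. The closed sets form a convex geometry, and the next lemma is standard in that theory \cite{EJ}.

\begin{lemma}\label{lemord}
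(i) The set $\ext A$ is free. If $B$ is free, then $\ext A=B$ if and only if $B\subset A\subset\cl B$.

(ii) If $<$ is admissible and $A\ne\emptyset$, then $\max_<A\in\ext A$.

(iii) If $I$ is finite, then every closed set is an initial segment of an admissible order.
\end{lemma}
\begin{proof}
(i) The sets $A$ and $\ext A$ have the same maximum in each order from $\cO$. Hence $\ext A$ is free and $A\subset\cl(\ext A)$. Conversely, if $B\subset A\subset\cl B$, then $A$ and $B$ have the same maxima, so $\ext A=\ext B$.

(ii) Let $a=\max_<A$. The set $\{b:b<a\}$ is closed. So an initial segment of some $\prec\,\in\cO$ contains it and omits $a$. Then $a=\max_\prec A$.

(iii) Let $F\subsetneq H$ be closed. Since $H\subset\cl(\ext H)$, some point $a=\max_\prec H$, $\prec\,\in\cO$, lies outside $F$. The set $H\setminus\{a\}=H\cap\{b:b\prec a\}$ is closed and contains $F$. Removing points in this way, we pass from $I$ to $F$ and then from $F$ to $\emptyset$ through closed sets. The reverse of the order of removal is the required order.
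\end{proof}

For a free set $B$ and a Walsh polynomial $f$, define
$$
P_Bf=\sum_{A:\ \ext A=B}\hat f(A)w_A,\qquad Sf=\Big(\sum_{B}(P_Bf)^2\Big)^{1/2}.
$$
Suppose that $\cO$ is locally finite. By Lemma \ref{lemord}(i), the range of $P_B$ consists of the products of $w_B$ with arbitrary functions of $(r_a)_{a\in\cl B\setminus B}$. It therefore has a basis of disjointly supported functions
\begin{equation}\label{haar}
h_{B,s}=w_B\prod_{a\in\cl B\setminus B}\frac{1+s_ar_a}{2},\qquad s\in\{-1,1\}^{\cl B\setminus B}.
\end{equation}
We call the family of all $h_{B,s}$ the {\it Haar system of $\cO$}. It is orthogonal, and its linear span is the set of Walsh polynomials.

\begin{ex}
The usual order on $\mathbb N$ has breadth $1$, and \eqref{haar} is the classical Haar system. Now let $I$ be the union of $d$ disjoint copies of $\mathbb N$. Take $d$ orders, where the $j$-th one places the $j$-th copy last and each of them keeps the usual order within every copy. The breadth is $d$, and \eqref{haar} is the tensor Haar system in $d$ variables.
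\end{ex}

\subsection{An exponential estimate for martingales.}\label{aux2}

The following inequality is known; see \cite{CWW} for the scalar case and \cite{P} for the vector method. We include the short proof.

\begin{lemma}\label{lemexp}
Let $y_1,\dots,y_N$ be functions on $\{-1,1\}^N$ with values in a Euclidean space, such that $y_k$ depends only on $r_1,\dots,r_{k-1}$. Put $Y=\sum_kr_ky_k$ and $Q=(\sum_k|y_k|^2)^{1/2}$. Then
$$
\Prob\{|Y|\ge\lambda v,\ Q\le v\}\le2e^{-\lambda^2/2},\qquad\lambda,v>0.
$$
\end{lemma}
\begin{proof}
The function $t\mapsto\cosh\sqrt t$ is convex, and $|x\pm y|^2=|x|^2+|y|^2\pm2\langle x,y\rangle$. So, for given $|x|$ and $|y|$, the sum $\cosh|x+y|+\cosh|x-y|$ is largest for collinear vectors. Therefore
$$
\tfrac12\big(\cosh|x+y|+\cosh|x-y|\big)\le\cosh|x|\cosh|y|\le e^{|y|^2/2}\cosh|x|.
$$
Integrating successively in $r_N,\dots,r_1$, we get $\E\big(\cosh(s|Y|)e^{-s^2Q^2/2}\big)\le1$ for $s>0$. If $s=\lambda/v$, then the integrand is at least $\frac12e^{\lambda^2/2}$ on the set in question.
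\end{proof}

\subsection{A set-valued version of Todorcevic's function.}\label{aux3}

The next construction follows that of the function $\rho$ in \cite{T}, with unions in place of maxima; compare \cite{N1}.

\begin{lemma}\label{lemrho}
Assume $\square_\kappa$. There are finite sets $\rho(\alpha,\beta)=\rho(\beta,\alpha)\subset\kappa$, $\alpha,\beta<\kappa^+$, such that $\rho(\alpha,\alpha)=\emptyset$ and the following hold:

(a) if $\alpha\le\beta\le\gamma$, then $\rho(\alpha,\beta)\,\triangle\,\rho(\alpha,\gamma)\subset\rho(\beta,\gamma)$;

(b) the set $N(\gamma,R)=\{\alpha\le\gamma:\rho(\alpha,\gamma)\subset R\}$ is finite for every $\gamma<\kappa^+$ and every finite $R\subset\kappa$.
\end{lemma}
\begin{proof}
Extend the square sequence by $C_{\gamma+1}=\{\gamma\}$, and let $c_\gamma$ be the increasing enumeration of $C_\gamma$. For $\alpha<\gamma$, let $i(\alpha,\gamma)$ be the least $i$ with $c_\gamma(i)\ge\alpha$. Write $i(\alpha,\gamma)=\lambda+m$, where $m<\omega$ and $\lambda$ is zero or a limit ordinal, and put $J(\alpha,\gamma)=\{\lambda,\dots,\lambda+m\}\subset\kappa$. By recursion on the larger argument, define
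\begin{equation}\label{rho}
\rho(\alpha,\gamma)=J(\alpha,\gamma)\cup\bigcup_{j\in J(\alpha,\gamma)}\rho(\alpha,c_\gamma(j)),\qquad\alpha<\gamma.
\end{equation}
These sets are finite. If $\alpha<\gamma$ belongs to $N(\gamma,R)$ and $i=i(\alpha,\gamma)$, then $i\in R$ and $\alpha\in N(c_\gamma(i),R)$. So (b) follows by induction on $\gamma$.

To prove (a), fix $\xi<\kappa$, and write $\alpha\trianglelefteq\beta$ if $\alpha\le\beta$ and $\xi\notin\rho(\alpha,\beta)$. We show by induction on $\gamma$ that
\begin{equation}\label{tree}
\text{if }\alpha\le\beta\trianglelefteq\gamma,\quad\text{then}\quad\alpha\trianglelefteq\beta\iff\alpha\trianglelefteq\gamma.
\end{equation}
We may assume that $\beta<\gamma$. By \eqref{rho},
\begin{equation}\label{known}
\xi\notin J(\beta,\gamma)\quad\text{and}\quad\xi\notin\rho(\beta,c_\gamma(j))\ \text{ for all }j\in J(\beta,\gamma).
\end{equation}
Let $\lambda=\min J(\beta,\gamma)$.

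Suppose first that $i(\alpha,\gamma)<\lambda$. Then $\delta=c_\gamma(\lambda)$ is a limit point of $C_\gamma$, and $\alpha<\delta\le\beta$. Since $C_\delta=C_\gamma\cap\delta$, we have $\rho(\alpha,\gamma)=\rho(\alpha,\delta)$. Moreover, $\delta\trianglelefteq\beta$ by \eqref{known}. So \eqref{tree} follows from the induction hypothesis for the triple $\alpha,\delta,\beta$.

Suppose now that $i(\alpha,\gamma)\ge\lambda$, so that $J(\alpha,\gamma)\subset J(\beta,\gamma)$. Put $\delta=c_\gamma(i(\beta,\gamma))<\gamma$ and $T=\{\eta:\eta\trianglelefteq\delta\}$. The induction hypothesis for $\delta$ says that
\begin{equation}\label{branch}
\text{if }\eta\le\eta'\text{ and }\eta'\in T,\quad\text{then}\quad\eta\in T\iff\xi\notin\rho(\eta,\eta').
\end{equation}
By \eqref{known}, $\beta\in T$. Each $c_\gamma(j)$, $j\in J(\beta,\gamma)$, either equals $\delta$ or is less than $\beta$, so it lies in $T$ by \eqref{known} and \eqref{branch}. If $\alpha\in T$, then \eqref{branch} shows that $\xi$ belongs to none of the sets in \eqref{rho}, whence $\alpha\trianglelefteq\gamma$. Conversely, if $\alpha\trianglelefteq\gamma$, then $\alpha\trianglelefteq c_\gamma(i(\alpha,\gamma))$, whence $\alpha\in T$. Finally, by \eqref{branch}, $\alpha\in T$ if and only if $\alpha\trianglelefteq\beta$. This proves \eqref{tree}.
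\end{proof}

\section{The main results.}\label{main}

\subsection{A pointwise condition implying Muckenhoupt's condition.}\label{main1}

In this subsection $I$ is finite and $\cO$ has breadth at most $d$, where $d\ge1$. For $B\subset I$ put
$$
D_Bf=\sum_{A:\ B\subset\ext A}\hat f(A)w_A,\qquad Gf=\Big(\sum_{B\ne\emptyset}(D_Bf)^2\Big)^{1/2}.
$$
Thus $D_\emptyset$ is the identity, and $D_B=0$ if $|B|>d$. The operator $G$ is sublinear, and it does not refer to any particular order.

\begin{prop}\label{propA2}
Let $W>0$ and $GW\le\Lambda W$ pointwise, where $\Lambda\ge1$. Then, for every closed set $F$,
$$
\E_FW\cdot\E_F(W^{-1})\le C_d\Lambda,
$$
where $C_d$ depends only on $d$.
\end{prop}
\begin{proof}
By Lemma \ref{lemord}(iii), we may assume that $I=\{1,\dots,N\}$, that the usual order is admissible, and that $F=\{1,\dots,m\}$, $0\le m\le N$. Write $\E_k=\E_{\{1,\dots,k\}}$. Below, $B$ runs over the subsets of $I\setminus F$. Put $t(B)=\max B$, $t(\emptyset)=m$, and
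$$
Z_B=\E_{t(B)}D_BW,\qquad Q_j=\Big(\sum_{|B|=j}Z_B^2\Big)^{1/2}.
$$
In particular, $Q_0=\E_FW$ and $Q_{d+1}=0$.

By Lemma \ref{lemord}(ii), $\max A=k$ if and only if $A\subset\{1,\dots,k\}$ and $k\in\ext A$. Comparing Walsh coefficients, we obtain the key identity
\begin{equation}\label{key}
(\E_k-\E_{k-1})D_BW=\E_kD_{B\cup\{k\}}W=Z_{B\cup\{k\}},\qquad k>t(B).
\end{equation}
Hence $r_kZ_{B\cup\{k\}}$ depends only on $r_1,\dots,r_{k-1}$, and
\begin{equation}\label{expand}
D_BW=Z_B+\sum_{k>t(B)}Z_{B\cup\{k\}}.
\end{equation}

For $0\le j\le d$, let $Y_j$ be the Euclidean vector whose coordinates, indexed by the sets $B$ with $|B|=j$, are the sums over $k$ in \eqref{expand}. Then $Y_j=\sum_{k>m}r_ky_{j,k}$, where the $B$-th coordinate of $y_{j,k}$ is $r_kZ_{B\cup\{k\}}$ if $k>t(B)$, and zero otherwise. Every set of size $j+1$ is uniquely written as $B\cup\{k\}$ with $k>t(B)$. Therefore
\begin{equation}\label{bracket}
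\sum_{k>m}|y_{j,k}|^2=Q_{j+1}^2.
\end{equation}
Also, \eqref{expand} and the assumptions $GW\le\Lambda W$, $\Lambda\ge1$ give
\begin{equation}\label{step}
Q_j\le\Lambda W+|Y_j|,\qquad0\le j\le d.
\end{equation}

Fix the values of $r_1,\dots,r_m$, and let $\Prob'$ be the distribution of the remaining signs. Now $Q_0$ is a positive constant. Given $\lambda\ge1$, put $v_j=(2\lambda)^{-j}Q_0$. Consider a point at which $\Lambda W\le v_d/2$, and let $j$ be the largest index in $\{0,\dots,d\}$ such that $Q_j\ge v_j$ at this point. Such an index exists, since $Q_0=v_0$. Then $Q_{j+1}\le v_{j+1}$, also when $j=d$, and \eqref{step} yields $|Y_j|\ge v_j/2=\lambda v_{j+1}$. Thus, by \eqref{bracket} and Lemma \ref{lemexp},
\begin{align*}
\Prob'\{Q_0/W\ge2\Lambda(2\lambda)^d\}&\le\sum_{j=0}^d\Prob'\{|Y_j|\ge\lambda v_{j+1},\ Q_{j+1}\le v_{j+1}\}\\
&\le2(d+1)e^{-\lambda^2/2}.
\end{align*}
Integrating this tail estimate, we arrive at
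$$
Q_0\,\E_F(W^{-1})\le2^{d+1}\Lambda\Big(1+2d(d+1)\int_1^\infty\lambda^{d-1}e^{-\lambda^2/2}\,d\lambda\Big),
$$
as required.
\end{proof}

\subsection{The Littlewood--Paley inequality for families of finite breadth.}\label{main2}

\begin{theor}\label{thLP}
For every $d\ge1$ and $1<p<\infty$ there is $K=K(d,p)$ with the following property. If $\cO$ is a family of linear orders of breadth at most $d$ on a set $I$, then for every Walsh polynomial $f$ on $\Omega_I$ we have
\begin{equation}\label{LP}
K^{-1}\|f\|_p\le\|Sf\|_p\le K\|f\|_p
\end{equation}
and
\begin{equation}\label{mult}
\Big\|\sum_B\varepsilon_BP_Bf\Big\|_p\le K\|f\|_p\qquad\text{whenever }|\varepsilon_B|\le1.
\end{equation}
\end{theor}
\begin{proof}
Restricting the orders to a finite set containing all the variables of $f$ does not change the functions $P_Bf$. So we assume that $I$ is finite. All constants below depend only on $d$ and on the exponent.

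For a fixed $p$, inequality \eqref{LP} implies \eqref{mult}, because $S(\sum\varepsilon_BP_Bf)\le Sf$. The converse follows from Khintchine's inequality. For $p=2$ both hold by orthogonality. We will prove that \eqref{mult} for $p=q\ge2$ implies \eqref{LP} for $p=2q$. This gives \eqref{mult} for $p=2,4,8,\dots$. The operators in \eqref{mult} are self-adjoint, so duality and the Riesz--Thorin theorem then give all $1<p<\infty$.

So, assume \eqref{mult} for $p=q$ with constant $K$. By duality, it holds with the same constant for $u=q/(q-1)$.

{\it Step 1: boundedness of $G$.} For any signs $\theta_B$ we have
$$
\sum_{B\ne\emptyset}\theta_BD_B=\sum_{H\text{ free}}\Big(\sum_{\emptyset\ne B\subset H}\theta_B\Big)P_H,
$$
and the inner sums do not exceed $2^d$ in absolute value. Hence this operator has norm at most $2^dK$ on $L^u$. Let the $\theta_B$ be independent random signs. The lower constant in Khintchine's inequality is at least $1/2$ for exponents $u\ge1$, and so
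$$
\|Gf\|_u\le\Lambda\|f\|_u,\qquad\text{where }\Lambda=2^{d+1}K.
$$

{\it Step 2: the majorant.} Let $g\ge0$ and $\|g\|_u\le1$. Put
$$
W=\sum_{k=0}^\infty(2\Lambda)^{-k}G^k(1+g),
$$
where $G^k$ is the $k$-th iterate of $G$. Then $W\ge1+g$ and $\|W\|_u\le4$. Since $G$ is sublinear, $GW\le2\Lambda W$. By Proposition \ref{propA2}, inequality \eqref{weight} holds for this $W$ and for {\it every} admissible order, with the same constant $c=c(2C_d\Lambda)$.

{\it Step 3: a weighted estimate for $S$.} For each tuple $t=(a_1,\dots,a_j)\in I^j$, $0\le j<d$, choose an admissible order $<_t$ having $\cl\{a_1,\dots,a_j\}$ as an initial segment. For a nonempty set $A$, define tuples $t_j(A)\in I^j$ as follows: $t_0(A)$ is empty, and $t_{j+1}(A)$ is obtained from $t=t_j(A)$ by appending $\max_{<_t}A$.

By Lemma \ref{lemord}(ii), all the entries lie in $\ext A$, and so $t_d(A)=t_d(\ext A)$. Let $B$ be the set of entries of $t_j(A)$, and suppose that $B\ne\ext A$. Then $A\not\subset\cl B$, since otherwise $\ext A=\ext B\subset B$. Hence the next entry lies outside $\cl B$, and in particular it is new. Since $|\ext A|\le d$, the entries of $t_d(A)$ exhaust $\ext A$. Thus
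\begin{equation}\label{same}
t_d(A)=t_d(A')\iff\ext A=\ext A'.
\end{equation}

Let $\E f=0$. For $t\in I^j$, let $f_t$ be the sum of the terms $\hat f(A)w_A$ with $A\ne\emptyset$ and $t_j(A)=t$. Then $\E f_t=0$ and $\Delta_a^{<_t}f_t=f_{(t,a)}$. Apply \eqref{weight} to each $f_t$, with the order $<_t$, and sum over $t$. We see that the quantities $\sum_{t\in I^j}\E(f_t^2W)$ for consecutive values of $j$ agree up to the factor $c$. For $j=0$ this quantity is $\E(f^2W)$. For $j=d$ it is $\E((Sf)^2W)$, by \eqref{same}. Therefore
\begin{equation}\label{weightS}
c^{-d}\,\E(f^2W)\le\E\big((Sf)^2W\big)\le c^d\,\E(f^2W).
\end{equation}

{\it Step 4: passing to $L^{2q}$.} By \eqref{weightS} and H\"older's inequality,
$$
\E\big((Sf)^2g\big)\le c^d\,\E(f^2W)\le4c^d\|f\|_{2q}^2,\qquad
\E(f^2g)\le c^d\,\E\big((Sf)^2W\big)\le4c^d\|Sf\|_{2q}^2.
$$
Taking the supremum over $g$, we obtain \eqref{LP} for $p=2q$ and mean zero $f$. For general $f$ it remains to note that $(Sf)^2=(\E f)^2+(S(f-\E f))^2$.
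\end{proof}

\begin{cor}\label{corhaar}
If $\cO$ is locally finite and has breadth at most $d$, then its Haar system is an unconditional basis of $L^p(\Omega_I)$ for every $1<p<\infty$, with a constant depending only on $d$ and $p$.
\end{cor}
\begin{proof}
For fixed $B$ the functions $h_{B,s}$ are disjointly supported. So, if $f=\sum c_{B,s}h_{B,s}$, then $(Sf)^2=\sum c_{B,s}^2h_{B,s}^2$. This expression does not depend on the signs of the coefficients, and \eqref{LP} applies.
\end{proof}

\begin{rem}
For $p\ne2$, finite breadth is also necessary for \eqref{LP}. Let $B$ be a free set of size $d$. All its subsets are free. Hence $f=\prod_{a\in B}(1+r_a)$ satisfies $Sf=2^{d/2}$, while $\|f\|_p=2^{d(1-1/p)}$. Thus $K\ge2^{d|1/2-1/p|}$.
\end{rem}

\subsection{Unconditional bases in density $\aleph_n$.}\label{main3}

\begin{prop}\label{proporders}
Let $0\le n<\omega$, and assume $\square_{\omega_k}$ for $1\le k<n$. Then there is a locally finite family of linear orders on $\omega_n$ of breadth at most $n+1$.
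\end{prop}
\begin{proof}
For $n=0$ take the usual order on $\omega$. Suppose that $\square_\kappa$ holds and that $\cO$ is a locally finite family of breadth at most $d$ on $\kappa$. It suffices to construct a locally finite family of breadth at most $d+1$ on $\kappa^+$.

Let $\rho$ be given by Lemma \ref{lemrho}. For $\prec\,\in\cO$ and $\gamma<\kappa^+$, define an order $\prec_\gamma$ on $\kappa^+$ as follows. For $\alpha\le\gamma$ put $m(\alpha)=\max_\prec\rho(\alpha,\gamma)$, where the maximum of the empty set is an extra element preceding all of $\kappa$. The ordinals $\alpha\le\gamma$ come first. They are compared by $m(\alpha)$ in the order $\prec$, and ties are broken by the usual order. The ordinals greater than $\gamma$ follow in their usual order. We show that the family of all $\prec_\gamma$ is as required.

Let $A\subset\kappa^+$ be finite and nonempty. Let $\beta$ be its largest ordinal, and put
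$$
R=\bigcup_{\alpha\in A}\rho(\alpha,\beta).
$$
Suppose that $a=\max_{\prec_\gamma}A$ differs from $\beta$. Then $\beta\le\gamma$, and $\xi=m(a)$ is strictly greater than $m(\beta)$, because a tie would be resolved in favour of $\beta$. So $\xi\in\kappa$ and $\xi\notin\rho(\beta,\gamma)$. By Lemma \ref{lemrho}(a),
\begin{equation}\label{transfer}
\xi\in\rho(\alpha,\gamma)\iff\xi\in\rho(\alpha,\beta)\qquad\text{for all }\alpha\in A.
\end{equation}
In particular, $\xi\in R$. Since $\beta\in A$, the same lemma shows that $R$ is contained in $\bigcup_{\alpha\in A}\rho(\alpha,\gamma)$, and $\xi$ is the $\prec$-maximum of this union. Hence $\xi=\max_\prec R\in\ext R$.

Moreover, $a$ is the largest ordinal $\alpha\in A$ with $\xi\in\rho(\alpha,\gamma)$. By \eqref{transfer}, it is the largest $\alpha\in A$ with $\xi\in\rho(\alpha,\beta)$. Thus $a$ is determined by $A$ and $\xi$. There are at most $d$ choices of $\xi$, so $A$ has at most $d+1$ maxima, counting $\beta$.

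To check local finiteness, let $R_\prec$ be the least initial segment of $\prec\,\in\cO$ containing $R$. The set $\{\alpha\le\beta:\rho(\alpha,\beta)\subset R_\prec\}$ is an initial segment of $\prec_\beta$, and it contains $A$. Intersecting these sets over all $\prec\,\in\cO$, we get $\cl A\subset N(\beta,\cl R)$. The last set is finite by Lemma \ref{lemrho}(b).
\end{proof}

\begin{theor}\label{thbasis}
Let $n<\omega$, and assume $\square_{\omega_k}$ for $1\le k<n$. If $1<p<\infty$, then every space $L^p(\mu)$ of density at most $\aleph_n$ has an unconditional basis, with a constant depending only on $n$ and $p$.
\end{theor}
\begin{proof}
By Maharam's theorem, $L^p(\mu)$ is an $\ell^p$-sum of spaces $L^p(\Omega_I)$ with $I\subset\omega_n$. Restrict the orders from Proposition \ref{proporders} to each $I$. The restricted families are locally finite and have breadth at most $n+1$. By Corollary \ref{corhaar}, the summands have unconditional bases with a common constant. The union of these bases is the required one.
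\end{proof}

\subsection{The threshold $\aleph_\omega$ for $L^p$-spaces and symmetric spaces.}\label{main4}

For $X=L^p$ the next statement is essentially the theorem of Enflo and Rosenthal \cite{ER}. We give a proof, based on Kuratowski's free set argument, that works for all separable symmetric spaces. It uses no additional axioms.

\begin{prop}\label{propER}
Let $X$ be a separable symmetric space, and let $U$ be a Banach space with an unconditional basis. If the spaces $X(\Omega_{\omega_n})$, $1\le n<\omega$, embed into $U$ with uniformly bounded distortion, then $X=L^2$ up to equivalence of norms.
\end{prop}
\begin{proof}
Fix $n$ and an embedding $T:X(\Omega_{\omega_n})\to U$. Each vector $Tw_A$ has countable support with respect to the basis of $U$. Each coordinate functional composed with $T$ is given by an integrable function, so it is nonzero on only countably many $w_A$. Let $\varphi(A)$ be the union of all $A'$ for which the supports of $Tw_A$ and $Tw_{A'}$ meet. Then $\varphi(A)$ is countable.

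Choose $b_n,b_{n-1},\dots,b_1$ successively, so that $b_k\in\omega_k\setminus\omega_{k-1}$ and $b_k\notin\varphi(A)$ for all finite $A\subset\omega_{k-1}\cup\{b_{k+1},\dots,b_n\}$. This is possible, since only $\aleph_{k-1}$ points are excluded. The set $B=\{b_1,\dots,b_n\}$ satisfies $\varphi(A)\cap B\subset A$ for all $A\subset B$. If $A,A'\subset B$ and the supports of $Tw_A$ and $Tw_{A'}$ meet, then $A'\subset A$ and $A\subset A'$. So the vectors $Tw_A$, $A\subset B$, are disjointly supported.

It follows that the Walsh system on $\{-1,1\}^n$ is unconditional in the norm of $X$, with a constant $K$ independent of $n$. By duality, the same holds in $X'$. Both norms dominate the $L^1$-norm. Averaging over the signs of the Walsh coefficients and using Khintchine's inequality, we get $\|f\|_2\le2K\|f\|_X$ and $\|f\|_2\le2K\|f\|_{X'}$ for all Walsh polynomials $f$. By duality, the second inequality gives $\|f\|_X\le2K\|f\|_2$. Hence $X=L^2$.
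\end{proof}

In the remaining statements we assume that
\begin{equation}\label{squares}
\square_{\omega_k}\text{ holds for all }1\le k<\omega.
\end{equation}
By \S\,\ref{prel3}, this is true in $\mathbf L$, and it is true whenever no $\omega_k$ is a Mahlo cardinal in $\mathbf L$.

\begin{theor}\label{thLp}
Assume \eqref{squares}. Let $\mu$ be a finite measure and let $1<p<\infty$, $p\ne2$. The following conditions are equivalent:

(a) $L^p(\mu)$ has an unconditional basis;

(b) $L^p(\mu)$ embeds into a Banach space with an unconditional basis;

(c) the density of $L^p(\mu)$ is less than $\aleph_\omega$.
\end{theor}
\begin{proof}
The implication $(a)\Rightarrow(b)$ is trivial, and $(c)\Rightarrow(a)$ is Theorem \ref{thbasis}. If (c) fails, then, by Maharam's theorem, $L^p(\mu)$ contains isometric copies of all the spaces $L^p(\Omega_{\omega_n})$. So (b) fails by Proposition \ref{propER}.
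\end{proof}

\begin{theor}\label{thsym}
Assume \eqref{squares}. Let $X\ne L^2$ be a separable symmetric space and let $\kappa$ be an infinite cardinal. Then $X(\Omega_\kappa)$ has an unconditional basis if and only if $1<p_X\le q_X<\infty$ and $\kappa<\aleph_\omega$.
\end{theor}
\begin{proof}
Suppose that there is an unconditional basis. Since $X$ embeds into $X(\Omega_\kappa)$, the condition on the indices follows from \S\,\ref{prel1}. The inequality $\kappa<\aleph_\omega$ follows from Proposition \ref{propER}.

Conversely, let $\kappa=\omega_n$, and take the Haar system of the family from Proposition \ref{proporders}. Any finite part of this system depends only on the variables from a finite closed set $F$, and the functions $h_{B,s}$ with $B\subset F$ form a basis of the functions on $\Omega_F$. Identify the points of $\Omega_F$ with the dyadic intervals of length $2^{-|F|}$. Compose a change of signs in this basis with the averaging over these intervals. By Corollary \ref{corhaar}, the resulting operators are bounded on $L^p[0,1]$ for each $1<p<\infty$, uniformly in $F$ and in the signs. By Boyd's theorem, they are uniformly bounded on $X$. Since Walsh polynomials are dense in $X(\Omega_\kappa)$, the proof is complete.
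\end{proof}

\begin{cor}
Assume \eqref{squares}. Let $M$ be an Orlicz function such that $1<\alpha_M^\infty\le\beta_M^\infty<\infty$ and $L_M\ne L^2$. Then $L_M(\Omega_\kappa)$ has an unconditional basis if and only if $\kappa<\aleph_\omega$.
\end{cor}

\begin{rem}\label{remZFC}
Square principles enter only through Proposition \ref{proporders}, and for $n\ge2$ some additional assumption is needed there. Indeed, the finite closed sets form a lattice of cardinality $\aleph_n$ with finite principal ideals, in which every finite join is the join of at most $n+1$ of its terms. Notaro \cite{N2} proved that, relative to a Mahlo cardinal, it is consistent that no such lattice exists. On the other hand, by Corollary \ref{corhaar}, a locally finite family of any finite breadth on $\omega_n$ would suffice for our purposes. We do not know whether such a family, or an unconditional basis of $L^p(\Omega_{\omega_2})$, $p\ne2$, can be obtained in ZFC alone.
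\end{rem}

\end{document}
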